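\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vr}{\varrho}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}

\begin{document}

\title{\bf ON THE MIGRATION OF A CLOUD OF RIGID BALLS\\ ACROSS A VISCOUS CHANNEL FLOW:\\ THE SEGR\'E--SILBERBERG EFFECT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study weak solutions of the Navier--Stokes--Newton system for a cloud of rigid balls of radius $r$ in a plane Poiseuille flow. On bounded time intervals, small balls are expected to follow the fluid. We determine their motion on the time scale $r^{-3}$, where they no longer do.

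\noindent$\bullet$ Below the energy stability threshold, each of $N\approx r^{-\beta}$ balls crosses the streamlines according to an explicit ordinary differential equation. The cloud focuses on finitely many planes parallel to the walls.

\noindent$\bullet$ The walls repel the balls. For small Reynolds number and large horizontal period, so does the centre plane. This is the Segr\'e--Silberberg effect, whose theory has rested on formal expansions and numerical computation.
\end{abstract}

{\small\noindent{\bf 2020 Mathematics Subject Classification:} 35Q30, 74F10, 76D05, 76T20.}

\section{Introduction}

We consider $N$ rigid balls $B_n(t)=B(h_n(t),r)$ with mass densities $0<\vr_n\le\overline\vr$, carried by a Newtonian fluid between the walls $x_3=\pm1$. The fluid has unit density and viscosity and is driven by a constant pressure gradient $-2\kappa e_1$:
\begin{equation}\label{i1}
\Div u=0,\qquad \partial_tu+u\cdot\nabla u+\nabla p=\Delta u+2\kappa e_1 .
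\end{equation}
It adheres to the walls and to the balls,
\begin{equation}\label{i2}
u|_{x_3=\pm1}=0,\qquad u|_{\partial B_n}=\dot h_n+\omega_n\times(x-h_n).
\end{equation}
With $m_n=\vr_n|B_n|$ and $\mathbb T=\nabla u+\nabla^tu-p\mathbb I$, Newton's laws read
\begin{equation}\label{i3}
m_n\ddot h_n=\int_{\partial B_n}\mathbb T\mathbf n+2\kappa|B_n|e_1,\qquad
\tfrac25m_nr^2\dot\omega_n=\int_{\partial B_n}(x-h_n)\times\mathbb T\mathbf n .
\end{equation}
Without balls, the system is solved by the Poiseuille flow
\[
\mathbf U=U(x_3)e_1,\qquad U(z)=\kappa(1-z^2).
\]
The number $\kappa>0$ is the Reynolds number of the channel.

\subsection{Migration across streamlines}

A single shrinking body leaves no trace on a viscous flow, see Lacave and Takahashi \cite{LT} and He and Iftimie \cite{HI}. Feireisl, Roy and Zarnescu \cite{FRZ} allowed the number of bodies to grow logarithmically. Bravin, Feireisl, Roy and Zarnescu \cite{BFRZ} reached a negative power of $r$. They also showed, by a relative energy argument, that the centres of the balls converge to trajectories of the limit flow. For a Stokes fluid, mean-field limits of denser clouds have been obtained, for instance by Duerinckx \cite{Du} and by H\"ofer, Mecherbet and Schubert \cite{HMS}. These results concern time intervals independent of $r$.

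In a channel, a ball that follows the fluid keeps its distance from the walls. Experiments show that this fails in the long run. In 1961 Segr\'e and Silberberg \cite{SS} observed that spheres in a laminar pipe flow move away from both the wall and the axis and gather at an intermediate distance. The same happens in plane channels, and the effect underlies inertial microfluidics \cite{DC}. It is excluded in Stokes flow by reversibility, see Bretherton \cite{Br}, so it must come from inertia.

The lateral velocity of one ball has been computed by formal expansions: by Cox and Brenner \cite{CB}, Ho and Leal \cite{HL} and Vasseur and Cox \cite{VC} for small $\kappa$, and by Schonberg and Hinch \cite{SH} and Asmolov \cite{As} for finite $\kappa$. These authors assume a quasi-steady flow and evaluate the resulting lift numerically. Rigorous work on lift in channels, such as \cite{BGG}, concerns steady flow past a body subject to a restoring force. We are not aware of a proof that solutions of \eqref{i1}--\eqref{i3} exhibit the effect, even for one ball.

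We give such a proof, for all weak solutions starting near the Poiseuille flow and for a cloud of $N\approx r^{-\beta}$ balls. There are three difficulties.

\begin{itemize}
\item The lateral velocity is of order $r^3$, and the relative energy bounds it only by $r^{5/2}$. We identify it by testing the momentum equation with an adjoint field attached to the ball. This is a time-dependent version, for weak solutions, of the reciprocal argument in \cite{CB,HL}.
\item Every other ball induces a lateral velocity of the same order $r^3$. We show that these contributions average out as the balls overtake one another.
\item The direction of migration is decided by integrals of hyperbolic functions. We determine their signs without numerical computation.
\end{itemize}

\subsection{Organization of the paper}

Section \ref{m} defines weak solutions and states the results. Section \ref{L} finds the sign of the lift near the walls and near the centre plane. In Section \ref{A} we construct the approximate solution and the test functions. Section \ref{E} contains the relative energy estimate, and Section \ref{T} the convergence of the trajectories.

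\section{Main results}\label{m}

\subsection{Geometry of the physical space}

We work in the periodic slab
\[
\Omega=(\R/2L\mathbb Z)^2\times(-1,1),\qquad L\ge1 .
\]
We write $x=(x',z)$ and $h_n=(h_n',z_n)$, and call $z_n$ the \emph{height} of the $n$-th ball. Let
\[
V=\{w\in W^{1,2}_0(\Omega;\R^3)\mid\Div w=0\}.
\]
The energy stability threshold $\kappa_E$ is the largest number such that
\begin{equation}\label{m1}
\Big|\int_\Omega U'w_1w_3\Big|\le\frac{\kappa}{\kappa_E}\|\nabla w\|_2^2\quad\mbox{for all } w\in V .
\end{equation}
Poincar\'e's inequality gives $\kappa_E\ge\pi^2/4$ for every $L$. The computed value for the unbounded channel is about $49.6$, see \cite{JC}. Throughout the paper, $0<\kappa<\kappa_E$.

\subsection{Weak solutions}

Set $\vr=1+\sum_n(\vr_n-1)\mathbf 1_{B_n(t)}$ and $D_t=\partial_t+u\cdot\nabla$. A field is \emph{rigid} on a set if its symmetric gradient vanishes there.

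\begin{Definition}[\bf Weak solution]
The functions $u,h_1,\dots,h_N$ form a weak solution with initial velocity $u_0$ if the following holds.
\begin{itemize}
\item {\bf Regularity.} $u\in L^\infty_{\rm loc}([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);V)$, and each $h_n$ is locally Lipschitz.
\item {\bf Compatibility.} The balls are disjoint subsets of $\Omega$. For a.a.\ $t$, $u$ is rigid on each of them and $u(t,h_n)=\dot h_n$.
\item {\bf Mass conservation.} $\partial_t\vr+\Div(\vr u)=0$ in distributions.
\item {\bf Balance of momentum.} For every $C^1$ field $\varphi$ with values in $V$ that is rigid near the balls,
\begin{equation}\label{m2}
\ddt\int_\Omega\vr u\cdot\varphi=\int_\Omega\big(\vr u\cdot D_t\varphi-\nabla u:\nabla\varphi+2\kappa\varphi_1\big).
\end{equation}
\item {\bf Energy inequality.}
\begin{equation}\label{m3}
\ddt\int_\Omega\tfrac12\vr|u|^2+\int_\Omega|\nabla u|^2\le2\kappa\int_\Omega u_1 .
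\end{equation}
\end{itemize}
Relations \eqref{m2}, \eqref{m3} are tested against nonnegative functions in $C^1_c[0,\infty)$, with initial values computed from $u_0$.
\end{Definition}

This is the class used in \cite{BFRZ}, here with no-slip walls. For the construction of such solutions see \cite{Fe,GLS}. Our results apply to every weak solution.

As long as there is no contact, \eqref{m2} extends to all fields $\varphi$ with
\begin{equation}\label{m4}
\varphi\in L^\infty(0,T;V),\qquad\partial_t\varphi\in L^\infty(0,T;L^2),\qquad\varphi(t)\mbox{ rigid on each }B_n(t).
\end{equation}
This is the usual density argument, cf.\ \cite{SST}. Locally in time, one fixes the balls by a volume preserving change of variables that is a translation near each ball. One then subtracts cut-offs of the rigid motions and approximates the remainder by compactly supported solenoidal fields.

\subsection{Main results}

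Let $\Lambda=\frac\pi L\mathbb Z^2\setminus\{0\}$. For $k\in\Lambda$ and $|s|<1$ put
\[
\Delta_k=\partial_z^2-|k|^2,\qquad U_s=U-U(s),\qquad \mathcal B_s=U_s\Delta_k-U''.
\]
Let $\psi_{k,s}$ solve the Orr--Sommerfeld problem
\begin{equation}\label{m5}
\Delta_k^2\psi-ik_1\mathcal B_s\psi=ik_1\big(\delta_s''+|k|^2\delta_s\big),\qquad\psi(\pm1)=\psi'(\pm1)=0 .
\end{equation}
The \emph{lift velocity} is
\begin{equation}\label{m6}
\lambda(s)=\frac{10\pi}3\,U'(s)\,\mu(s),\qquad\mu(s)=\frac1{4L^2}\sum_{k\in\Lambda}\psi_{k,s}(s).
\end{equation}
It is the periodic analogue of the quantity found formally in \cite{SH}.

\begin{Theorem}[\bf Lift velocity]\label{T1}
The series \eqref{m6} converges absolutely, and $\lambda$ is an odd real-analytic function on $(-1,1)$. Moreover:
\begin{enumerate}
\item[(i)] $\displaystyle\lim_{s\to\pm1}\lambda(s)=\mp\frac{55}{144}\kappa^2$.
\item[(ii)] There is $L_0$ such that $\lambda'(0)>0$ whenever $L\ge L_0$ and $0<\kappa<\kappa_0(L)$, for some $\kappa_0(L)>0$.
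\end{enumerate}
\end{Theorem}

The constant in (i) is $\frac{55}{576}U'(1)^2$, as predicted for a single wall by Cox and Hsu \cite{CH}. By (i), the equation $\dot\sigma=\lambda(\sigma)$ generates a flow $\Theta_\tau$, $\tau\ge0$, on $(-1,1)$.

\begin{Theorem}[\bf Migration law]\label{T2}
There is an absolute constant $\beta>0$ with the following property. Let $0<a<1$ and $\tau_0>0$, and let $r$ be sufficiently small in terms of $a,\tau_0,\kappa,L,\overline\vr$. Consider any weak solution, with any number $N$ of balls, such that
\begin{gather}
|z_n(0)|\le a,\qquad\big||z_n(0)|-|z_m(0)|\big|\ge r^\beta\quad\mbox{for }n\ne m,\label{m7}\\
\int_\Omega\vr(0)\,|u_0-\mathbf U|^2\le r^2.\label{m8}
\end{gather}
Then there is no contact on $[0,\tau_0r^{-3}]$. On this interval $\int_\Omega\vr|u-\mathbf U|^2\le Cr^2$ for a.a.\ $t$, and
\begin{equation}\label{m9}
\max_{1\le n\le N}\big|z_n(t)-\Theta_{r^3t}(z_n(0))\big|\le r^{1/3}.
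\end{equation}
\end{Theorem}

The horizontal positions and the densities $\vr_n\le\overline\vr$ are arbitrary. Condition \eqref{m7} admits $N\approx r^{-\beta}$ balls. It holds with probability tending to one for $N\le r^{-\beta/3}$ independent heights with a bounded density on $[-a,a]$. Condition \eqref{m8} allows the balls to be released from rest, which costs an energy of order $Nr^3$.

\subsection{Problem of focusing}

By Theorem \ref{T1}, the zero set $\cZ$ of $\lambda$ is finite. Every orbit of $\Theta_\tau$ is monotone and converges to a point of $\cZ$. If $\lambda'(0)>0$, then $\lambda$ has a positive zero, and no orbit other than $\{0\}$ converges to $0$. Together with \eqref{m9} and dominated convergence, this gives the first part of the next theorem. The second part is proved in Section \ref{T}.

\begin{Theorem}[\bf Segr\'e--Silberberg effect]\label{T3}
\ 
\begin{enumerate}
\item[(i)] Consider weak solutions satisfying \eqref{m7}, \eqref{m8} with $r\to0$ and $N=N(r)$. Let $\nu_r(t)=\frac1N\sum_n\delta_{z_n(t)}$ and suppose $\nu_r(0)\rightharpoonup\nu_0$. Then the weak limit
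\[
\nu_\infty=\lim_{\tau\to\infty}\ \lim_{r\to0}\ \nu_r(\tau r^{-3})
\]
exists and is a probability measure on the finite set $\cZ$. If $\lambda'(0)>0$ and $\nu_0(\{0\})=0$, then $\nu_\infty(\{0\})=0$.
\item[(ii)] Let $\lambda'(0)>0$, and let $0<z_-\le z_+<1$ be the least and the greatest positive zero of $\lambda$. Given $z^0\in(0,1)$ and $\delta>0$, there is $\tau_\delta$ such that, for small $r$, every weak solution with $N=1$, $z_1(0)=z^0$ and \eqref{m8} satisfies
\[
z_--\delta\le z_1(t)\le z_++\delta\quad\mbox{for all }t\ge\tau_\delta r^{-3}.
\]
\end{enumerate}
\end{Theorem}

The computations in \cite{HL,VC,SH} indicate that $z_-=z_+\approx0.6$ for small $\kappa$ in the unbounded channel. We prove neither this value nor the equality $z_-=z_+$. We also do not treat the circular pipe, and make no attempt to optimize $\beta$.

\section{The lift velocity}\label{L}

In this section we prove Theorem \ref{T1}, except for analyticity, which is shown in Lemma \ref{LA3}. Constants depend on $L$ and on an upper bound for $(1-\kappa/\kappa_E)^{-1}$. The reflection $z\mapsto-z$ shows that $\mu$ is even, so we take $s\ge0$. Complex conjugation, which exchanges $k$ and $-k$, shows that $\mu$ is real.

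\subsection{Reduction to a Green function}

For $\psi\in W^{2,2}_0(-1,1)$ we have $|k|^2\|\psi\|_2\le\|\Delta_k\psi\|_2$, and
\begin{equation}\label{L1}
\operatorname{Re}\int(\Delta_k^2\psi-ik_1\mathcal B_s\psi)\overline\psi
=\|\Delta_k\psi\|_2^2+\operatorname{Re}\Big(ik_1\int U'\psi'\overline\psi\Big)
\ge\Big(1-\frac\kappa{\kappa_E}\Big)\|\Delta_k\psi\|_2^2 .
\end{equation}
The inequality is \eqref{m1} applied to the real part of $e^{ik\cdot x'}(ik\psi'/|k|^2,\psi)$.

Let $G(z,s)$ be the Green function of $\Delta_k^2$ with the boundary conditions in \eqref{m5}, and let $H=(\partial_s^2+|k|^2)G$. On the half-line $y>0$, with $|k|=1$ and pole $t$, the corresponding functions are
\begin{align*}
g_0(y,t)&=\tfrac14\big[(1+|y-t|)e^{-|y-t|}-(1+y+t+2yt)e^{-y-t}\big],\\
g_1(y,t)&=\tfrac12\big[|y-t|e^{-|y-t|}-(t-y+2yt)e^{-y-t}\big],
\end{align*}
and
\[
(\partial_y^2-1)g_1=\delta_t-e^{-|y-t|}+(2t-1)e^{-y-t}.
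\]
Put $y=|k|(1-z)$ and $t=|k|(1-s)$. The differences $G-|k|^{-3}g_0$ and $H-|k|^{-1}g_1$ solve $\Delta_k^2f=0$. Their boundary data vanish at $z=1$ and are bounded by a polynomial in $|k|$ times $e^{-|k|}$ at $z=-1$. Hence these differences and their first two $z$-derivatives are $O(e^{-|k|/2})$. In particular,
\begin{equation}\label{L2}
|k|^3|G|+|k||H|+|k|^{-1}|\Delta_kH|\le Ce^{-|k||z-s|/8}\quad(z\ne s),\qquad|H(s,s)|\le Ce^{-|k|(1-s)/2}.
\end{equation}

Since $U_s(s)=0$, the Dirac mass in $\Delta_kH$ does not contribute to $\mathcal B_sH$, and $\|\mathcal B_sH\|_2\le C\kappa|k|^{-1/2}$. Thus \eqref{m5} has the unique solution $\psi=ik_1H+\widetilde\psi$, where $\widetilde\psi\in W^{2,2}_0$ solves
\[
\Delta_k^2\widetilde\psi-ik_1\mathcal B_s\widetilde\psi=-k_1^2\mathcal B_sH .
\]
By \eqref{L1}, $\|\Delta_k\widetilde\psi\|_2\le C\kappa|k|^{-1/2}$. We multiply the equation by $G$ and use $U_s=U'(s)(z-s)-\kappa(z-s)^2$. This gives
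\begin{equation}\label{L3}
\psi_{k,s}(s)=ik_1H(s,s)-k_1^2U'(s)I_1+\kappa k_1^2I_2+\varepsilon_k(s),
\end{equation}
where
\[
I_1=\int G\,(z-s)\Delta_kH\,dz,\qquad I_2=\int G\,\big((z-s)^2\Delta_kH-2H\big)dz,\qquad
\varepsilon_k=ik_1\int G\,\mathcal B_s\widetilde\psi\,dz .
\]
By \eqref{L2}, $\|U_sG\|_2\le C\kappa|k|^{-9/2}$ and $\|G\|_2\le C|k|^{-7/2}$. Therefore, uniformly in $s$,
\begin{equation}\label{L4}
|I_2|\le C|k|^{-5},\qquad|\varepsilon_k|\le C\kappa^2|k|^{-4}.
\end{equation}
Replacing $G,H$ by their half-line versions, we also get
\begin{equation}\label{L5}
I_1=-|k|^{-4}\,b\big(|k|(1-s)\big)+O(e^{-|k|/4}),\qquad b(t)=\int_0^\infty g_0\,(y-t)(\partial_y^2-1)g_1\,dy .
\end{equation}
Splitting the integral at $y=t$ gives
\begin{equation}\label{L6}
b(t)=-\tfrac14t^2\big(1-\tfrac23t+t^2\big)e^{-2t},\qquad\int_0^\infty b(t)\frac{dt}t=-\frac{11}{96}.
\end{equation}
Consequently the series \eqref{m6} converges absolutely and locally uniformly, and $\mu$ is continuous. The first term in \eqref{L3} is odd in $k$ and cancels in the sum.

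\subsection{The walls}

Let $s\to1$. For fixed $k$ we have $\|G(\cdot,s)\|_2\to0$. Hence $I_1$, $I_2$, $\varepsilon_k$ and the error term in \eqref{L5} tend to zero. By \eqref{L4}, \eqref{L5} and dominated convergence,
\[
\mu(s)=\frac{U'(s)}{4L^2}\sum_{k\in\Lambda}\frac{k_1^2}{|k|^4}\,b\big(|k|(1-s)\big)+o(1).
\]
This is a Riemann sum in $\xi=(1-s)k$. The integrand $\xi_1^2|\xi|^{-4}b(|\xi|)$ is bounded, continuous for $\xi\neq0$ and exponentially decaying. So
\[
\lambda(s)\to\frac{10\pi}3U'(1)^2\,\frac1{4\pi}\int_0^\infty b(t)\frac{dt}t=-\frac{55}{576}U'(1)^2=-\frac{55}{144}\kappa^2 ,
\]
which is Theorem \ref{T1}(i).

\subsection{The centre plane}

At $s=0$ write $I_2=-|k|^{-5}j(|k|)$. By \eqref{L3} and \eqref{L4},
\begin{equation}\label{L7}
\lambda'(0)=-\frac{20\pi}3\kappa\,\mu(0)=\frac{20\pi}3\kappa^2\Big[\frac1{4L^2}\sum_{k\in\Lambda}\frac{k_1^2}{|k|^5}j(|k|)+O(\kappa)\Big].
\end{equation}

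\noindent{\bf Step 1.} We compute $j$, writing $k$ for $|k|$. The functions $G,H$ are even in $z$. At $z=0+$ they satisfy $G'=0$, $G'''=\frac12$, $H'=\frac12$, $H'''=\frac32k^2$. Set $t=k(1-|z|)$ and
\[
\phi_1=t\sinh t,\qquad\phi_2=t\cosh t-\sinh t,\qquad P=\cosh2k,\qquad Q=\sinh2k .
\]
Then
\[
G=\frac{a_1\phi_1+a_2\phi_2}{2k^3(Q+2k)},\qquad H=\frac{b_1\phi_1+b_2\phi_2}{k(Q+2k)},
\]
where
\[
(a_1,a_2)=(k\sinh k,\,-\sinh k-k\cosh k),\qquad(b_1,b_2)=(k\sinh k-\cosh k,\,-k\cosh k).
\]
We have $\phi_1''-\phi_1=2\cosh t$ and $\phi_2''-\phi_2=2\sinh t$. Hence
\[
j(k)=\frac{2}{(Q+2k)^2}\sum_{l,m}a_lb_mM_{lm},\qquad M_{lm}=\int_0^k\phi_l\theta_m\,dt,
\]
with $\theta_1=\phi_1-(k-t)^2\cosh t$ and $\theta_2=\phi_2-(k-t)^2\sinh t$. The four integrals are
\begin{align*}
M_{11}&=\tfrac14k^2Q-\tfrac38kP+\tfrac5{16}Q-\tfrac16k^3-\tfrac14k,\\
M_{12}&=\tfrac14k^2P-\tfrac58kQ+\tfrac7{16}(P-1)+\tfrac18k^2+\tfrac1{24}k^4,\\
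M_{21}&=\tfrac14k^2P-\tfrac58kQ+\tfrac9{16}(P-1)-\tfrac18k^2-\tfrac1{24}k^4,\\
M_{22}&=\tfrac14k^2Q-\tfrac78kP+\tfrac{15}{16}Q-k .
\end{align*}
Using $P^2-Q^2=1$ and setting $x=2k$, we obtain $j(k)=F(x)/(\sinh x+x)^2$, where
\[
F(x)=\frac9{16}(\sinh x+x)(\cosh x-1)+\Big(\frac{x^4}{128}-\frac{x^2}8\Big)\sinh x-\Big(\frac{5x^3}{32}+\frac{x^5}{192}\Big)\cosh x-\frac{9x^3}{32}+\frac{x^5}{384}.
\]

\noindent{\bf Step 2.} We claim that
\begin{equation}\label{L8}
\int_0^\infty j(k)\frac{dk}{k^2}=2\int_0^\infty\frac{F(x)\,dx}{x^2(\sinh x+x)^2}>\frac1{240}.
\end{equation}
The Taylor series of $F$ is $\sum c_nx^n/n!$, over odd $n\ge7$, with
\[
c_n=\frac9{16}(2^{n-1}+n-1)+\frac{(n)_4}{128}-\Big[\frac{(n)_2}8+\frac{5(n)_3}{32}+\frac{(n)_5}{192}\Big].
\]
Here $(n)_l=n(n-1)\cdots(n-l+1)$. Thus $c_7=-\frac{21}4$, $c_9=\frac{45}8$ and $c_{11}=\frac{2981}{16}$. For $n=13$ the bracket equals $1092<\frac5{16}2^{12}$. For $n\ge13$ it grows by a factor less than $4$ when $n$ increases by $2$. Hence $c_n\ge2^{n-3}$ for $n\ge13$.

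Since $\sinh x\le\sinh x+x\le e^x$, the last integral in \eqref{L8} is at least
\[
\sum_{n\ge13\ \rm odd}\frac{2^{n-3}}{n!}\int_0^\infty x^{n-2}e^{-2x}dx-\frac1{960}\int_0^\infty\frac{x^5\,dx}{\sinh^2x}
=\frac14\sum_{n\ge13\ \rm odd}\frac1{n(n-1)}-\frac1{128}\sum_{m\ge1}\frac1{m^5}.
\]
The right-hand side exceeds $\frac1{96}-\frac1{120}=\frac1{480}$, which proves \eqref{L8}.

\medskip\noindent{\bf Step 3.} The function $k_1^2|k|^{-5}j(|k|)$ is continuous on $\R^2$ and is $O(|k|^{-3})$ at infinity. As $L\to\infty$, the normalized sum in \eqref{L7} therefore converges to $\frac1{4\pi}\int_0^\infty j(k)k^{-2}dk>0$. Taking first $L$ large and then $\kappa$ small proves Theorem \ref{T1}(ii).

\section{Approximate solutions and test functions}\label{A}

From now on, $d$ is a parameter with $4r<d<\frac12$, and all heights satisfy $|s|\le1-2d$. We write $A\lesssim B$, or $A=O(B)$, if $|A|\le Cd^{-p}B$ with $C=C(\kappa,L,\overline\vr)$ and an absolute constant $p$.

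In this section $X=x-(0,0,s)$ and $|X|_r=r+|X|$. The functions $U'$ and $U_s$ are evaluated at $z=s+X_3$. The superscript ``ev'' denotes the even part with respect to $X\mapsto-X$.

\subsection{Solenoidal cut-off}

Let $\chi\in C_c^\infty(B(0,1))$ be radial and equal to $1$ near $\{|X|\le\frac12\}$. Let $\mathfrak B$ be Bogovskii's right inverse of the divergence in the shell $\{\frac12<|X|<1\}$. It acts on functions of zero mean, maps $C_c^\infty$ to $C_c^\infty$, and maps $W^{l,2}_0$ boundedly to $W^{l+1,2}_0$, see \cite[Chapter III]{Ga}. After averaging over $O(3)$, it commutes with orthogonal maps.

For $\psi$ solenoidal with zero flux in the shell, put $\cC_1\psi=\chi\psi-\mathfrak B(\nabla\chi\cdot\psi)$. Let $\cC_\ell$ be the same operator at scale $\ell$. The field $\cC_\ell\psi$ equals $\psi$ for $|X|\le\ell/2$, vanishes for $|X|\ge\ell$, and is solenoidal. If $\psi$ is solenoidal in $B(0,\ell)$ with mean $\overline\psi$, then
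\begin{equation}\label{A1}
\|\nabla\cC_\ell(\psi-\overline\psi)\|_2\le C\|\nabla\psi\|_{L^2(B(0,\ell))}.
\end{equation}

Suppose that $(\psi,q)$ decays at infinity and that $-\Delta\psi+\nabla q$ is supported in $B(0,d/2)$. Then
\begin{equation}\label{A2}
-\Delta\cC_d\psi+\nabla\big(\chi(\cdot/d)q\big)=-\Delta\psi+\nabla q+\cJ\psi ,
\end{equation}
where $\cJ\psi$ is smooth, is supported in $\{d/2<|X|<d\}$, and depends linearly on $(\psi,q)$ in this shell. The operator $\cJ$ also commutes with orthogonal maps.

\subsection{Flow around one ball}

For $l=1,2$ let $\zeta^l$ be the decaying solenoidal field on $\R^3$ such that $X_3^le_1+\zeta^l$ is rigid on $B(0,1)$, and
\begin{equation}\label{A3}
\int\nabla\zeta^l:\nabla\varphi=0\quad\mbox{for all solenoidal }\varphi\in\dot W^{1,2}\mbox{ that are rigid on }B(0,1).
\end{equation}
These are the classical Stokes disturbances caused by a freely suspended sphere \cite{KK}. They are Lipschitz, and smooth on either side of the sphere. The field $\zeta^1$ is odd and $\zeta^2$ is even. At infinity,
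\[
\zeta^1=Z+O(|X|^{-4}),\qquad\zeta^2=O(|X|^{-3}),\qquad Z=-\frac52\frac{X_1X_3}{|X|^5}X,
\]
with the corresponding bounds for the derivatives and the pressures. By Fax\'en's law, the rigid motion $X_3^le_1+\zeta^l$ takes at the centre the value $0$ if $l=1$, and $\frac13e_1$ if $l=2$. The stresslet $Z$ satisfies
\begin{equation}\label{A4}
-\Delta Z+\nabla q=\frac{10\pi}3\big(e_1\partial_3\delta_0+e_3\partial_1\delta_0\big).
\end{equation}

Define
\[
\widehat\zeta_s(X)=U'(s)\,r\,\zeta^1(X/r)-\kappa r^2\zeta^2(X/r),\qquad\zeta_s=\cC_d\widehat\zeta_s,\qquad Z_s=U'(s)\,\cC_dZ .
\]
Then $\mathbf U+\zeta_s$ is rigid on $\{|X|<r\}$, and its value at the centre is $(U(s)-\kappa r^2/3)e_1$. With $\partial_s$ taken at fixed $X$,
\begin{equation}\label{A5}
|\zeta_s|+|\partial_s\zeta_s|+|X|_r|\nabla\zeta_s|\lesssim r^3|X|_r^{-2},\qquad
|\zeta_s^\ev|+|X|_r|\nabla\zeta_s^\ev|\lesssim r^5|X|_r^{-3}.
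\end{equation}

Let $\vr$ be a constant in $(0,\overline\vr]$ for $|X|<r$, and $1$ elsewhere. The residual of one ball, and its rescaled limit, are
\begin{align*}
R_s&=\vr\Big[U'\zeta_{s,3}\,e_1+\big((U_s+\kappa r^2/3)e_1+\zeta_s\big)\cdot\nabla\zeta_s\Big]+\cJ\widehat\zeta_s,\\
E_s&=U'Z_{s,3}\,e_1+U_s\partial_1Z_s+U'(s)\cJ Z .
\end{align*}
As a function of $(s,X)$, $E_s$ is a polynomial in $s$.

\begin{Lemma}[\bf Residual]\label{LA1}
We have $\|E_s\|_{6/5}+\|\partial_sE_s\|_{6/5}+\|E_s^\ev\|_2\lesssim1$ and
\begin{equation}\label{A6}
\|R_s-r^3E_s\|_{6/5}+\|(R_s-r^3E_s)^\ev\|_2\lesssim r^{7/2}.
\end{equation}
The second and third components of $E_s$ have zero mean in $x_1$.
\end{Lemma}

\begin{proof}
The field $Z_s$ is odd and of size $|X|^{-2}$. The odd and even parts of $U_s$ are $O(|X|)$ and $O(|X|^2)$. Those of $U'$ are $O(|X|)$ and $O(1)$. Separating parities and using \eqref{A5}, we find
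\[
|E_s|+|\partial_sE_s|\lesssim|X|^{-2},\quad|E_s^\ev|\lesssim|X|^{-1},\quad|R_s|\lesssim r^3|X|_r^{-2},\quad|R_s^\ev|\lesssim r^3|X|_r^{-1}.
\]
For $|X|>r$, the odd part of $\zeta_s-r^3Z_s$ is $O(r^5|X|^{-4})$ and its gradient is $O(r^5|X|^{-5})$. Also $\cJ\widehat\zeta_s-r^3U'(s)\cJ Z=O(r^5)$. Together with \eqref{A5}, this gives for $|X|>r$
\[
|R_s-r^3E_s|\lesssim r^5|X|^{-4},\qquad|(R_s-r^3E_s)^\ev|\lesssim r^5|X|^{-3}.
\]
Integrating over $|X|<r$ and over $r<|X|<d$ yields \eqref{A6}.

The second and third components of $Z$ are odd in $X_1$, hence so are those of $\cJ Z$. The remaining terms in these components of $E_s$ are $x_1$-derivatives.
\end{proof}

\subsection{The adjoint field}

The linearization at $\mathbf U$, in the frame moving with speed $U(s)$, is the form
\[
\mathfrak a_s(w,\varphi)=\int_\Omega\nabla w:\nabla\varphi+\big(U_s\partial_1w+U'w_3e_1\big)\cdot\varphi .
\]
By \eqref{m1} it is coercive on $V$, uniformly in $s$.

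Let $S_0=\frac1{8\pi}(e_3/|X|+X_3X/|X|^3)$ be the vertical Stokeslet. Put $S_r=(1+\frac{r^2}6\Delta)S_0$ for $|X|>r$, and $S_r=e_3/(6\pi r)$ for $|X|\le r$. Then $-\Delta S_r+\nabla q$ is $e_3$ times the uniform probability measure on $\{|X|=r\}$. The fields $O_r=\cC_dS_r$ and $O_0=\cC_dS_0$ are even. They satisfy
\begin{equation}\label{A7}
\begin{gathered}
|O_r|+|X|_r|\nabla O_r|\lesssim|X|_r^{-1},\\
|O_r-O_0|+|X||\nabla(O_r-O_0)|\lesssim\min\{|X|^{-1},r^2|X|^{-3}\}.
\end{gathered}
\end{equation}
We define $\Psi_s\in V$ by
\begin{equation}\label{A8}
\mathfrak a_s(w,\Psi_s)=\int_\Omega f_s\cdot w\quad\mbox{for all }w\in V,\qquad f_s=-\cJ S_0+U_s\partial_1O_0-U'O_{0,1}e_3 .
\end{equation}
Thus $\mathfrak a_s(w,O_0+\Psi_s)=w_3(0,0,s)$ for smooth $w\in V$.

\begin{Lemma}[\bf Adjoint field]\label{LA2}
The map $s\mapsto\Psi_s\in V$ is of class $C^1$, and
\begin{equation}\label{A9}
\|\Psi_s\|_{W^{2,2}}+\|\partial_s\Psi_s\|_{W^{1,2}}\lesssim1 .
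\end{equation}
The first component of $\Psi_s$ has zero mean in $x_1$. If $w\in V$ is rigid on $\{|X|<r\}$, then
\begin{equation}\label{A10}
\mathfrak a_s(w,O_r+\Psi_s)=w_3(0,0,s)+O\big(r^{3/2}\|\nabla w\|_2\big).
\end{equation}
\end{Lemma}

\begin{proof}
We have $|f_s|\lesssim|X|^{-1}$, and the $s$-derivative of $f_s$ at fixed $x$ is $O(|X|^{-2})$. So $f_s$ is bounded in $L^2$ and of class $C^1$ in $L^{6/5}$. Coercivity and the $W^{2,2}$ estimate for the Stokes system give \eqref{A9}.

The first component of $f_s$ has zero mean in $x_1$, because $(\cJ S_0)_1$ is odd in $X_1$. Take $w=w_1(x_2,x_3)e_1$ in \eqref{A8}. It follows that the $x_1$-mean of $\Psi_{s,1}$ is harmonic. As it vanishes on the walls, it is zero.

Finally, the mean of a rigid motion over a sphere is its value at the centre. By \eqref{A2} and \eqref{A8}, the error in \eqref{A10} equals
\[
\int w\cdot\big(\cJ S_r-\cJ S_0-U_s\partial_1(O_r-O_0)+U'(O_r-O_0)_1e_3\big).
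\]
By \eqref{A7}, the bracket is $O(r^{3/2})$ in $L^{6/5}$.
\end{proof}

\subsection{The lift as a pairing}

\begin{Lemma}\label{LA3}
The function $\lambda$ is real-analytic, and
\begin{equation}\label{A11}
\lambda(s)=-\int E_s\cdot\Psi_s-\int E_s^\ev\cdot O_0 .
\end{equation}
\end{Lemma}

\begin{proof}
{\bf Step 1.} Let $W'\in V$ solve $\mathfrak a_s(W',\varphi)=-\int E_s\cdot\varphi$ for all $\varphi\in V$. By \eqref{A2} and \eqref{A4}, the field $W=Z_s+W'$ satisfies
\[
-\Delta W+U_s\partial_1W+U'W_3e_1+\nabla q=\frac{10\pi}3U'(s)\big(e_1\partial_3+e_3\partial_1\big)\delta_{(0,0,s)} .
\]
We apply the operator $F\mapsto\partial_3\Div F-\Delta F_3$ and take Fourier coefficients in $x'$. This shows that
\[
\widehat W_3(k,\cdot)=\frac{10\pi}3U'(s)\,\psi_{k,s}\quad\mbox{for }k\in\Lambda .
\]
The coefficient $\widehat W'_3(0,\cdot)$ vanishes by incompressibility. For $k\in\Lambda$, the coefficients of $Z_{s,3}=W_3-W_3'$ are continuous in $z$. Since $Z_s$ is odd, their values at $z=s$ are odd in $k$.

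\medskip\noindent{\bf Step 2.} Let $m_\varepsilon(x')$ be an even two-dimensional mollifier, and let $*$ denote convolution in $x'$. The field $m_\varepsilon*(O_0+\Psi_s)$ belongs to $V$. By translation invariance and density,
\[
(m_\varepsilon*W_3')(0,0,s)=\mathfrak a_s\big(W',m_\varepsilon*(O_0+\Psi_s)\big)=-\int E_s\cdot m_\varepsilon*\Psi_s-\int E_s^\ev\cdot m_\varepsilon*O_0 .
\]
Here we used that $m_\varepsilon*O_0$ is bounded and even. By Step 1, the left-hand side is the series for $\lambda(s)$ with the extra factors $\widehat m_\varepsilon(k)$. Letting $\varepsilon\to0$ gives \eqref{A11}.

\medskip\noindent{\bf Step 3.} Fix $s_0$ and $d$ with $|s_0|<1-2d$. The second integral in \eqref{A11} is a polynomial in $s$. For the first, take $\vartheta\in C_c^\infty(-1,1)$ equal to $1$ on $[s_0-d,s_0+d]$. For $s$ near $s_0$, pull back by the diffeomorphism $x\mapsto x+(s-s_0)\vartheta(x_3)e_3$, using the Piola transform, which preserves $V$. The form $\mathfrak a_s$ becomes a coercive form whose coefficients are analytic in $s$ with values in $L^\infty$. The diffeomorphism is a translation on $B((0,0,s_0),d)$, so $f_s$ and $E_s$ become polynomials in $s$ with values in $L^{6/5}$. Inversion of operators is analytic, hence so is $\int E_s\cdot\Psi_s$.
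\end{proof}

This completes the proof of Theorem \ref{T1}.

\section{Relative energy}\label{E}

The next proposition is the main estimate. Its proof occupies this section and Section \ref{T}.

\begin{Proposition}[\bf Lateral displacement]\label{P}
There are an absolute constant $p\ge1$ and a constant $C=C(\kappa,L,\overline\vr)$ with the following property. Let $Cr\le d^p$. Let a weak solution satisfy \eqref{m8} and
\begin{equation}\label{E1}
|z_n|\le1-2d,\qquad\big||z_n|-|z_m|\big|\ge2d\quad(n\ne m)\qquad\mbox{on }[0,t_*].
\end{equation}
Then $\int_\Omega\vr|u-\mathbf U|^2\le Cr^2$ a.e.\ on $[0,t_*]$. Moreover, for all $n$ and $0\le t_1\le t_2\le t_*$,
\begin{equation}\label{E2}
\Big|z_n(t_2)-z_n(t_1)-r^3\int_{t_1}^{t_2}\lambda(z_n)\,dt\Big|\le Cd^{-p}r^{1/2}\big(1+r^3(t_2-t_1)\big).
\end{equation}
\end{Proposition}

Under \eqref{E1} we have $N\lesssim1$, and the balls $B(h_n,d)$ are disjoint subsets of $\Omega$. Set
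\[
v=\mathbf U+\sum_n\zeta_n,\qquad\zeta_n=\zeta_{z_n}(x-h_n),\qquad R_n=R_{z_n}(x-h_n),\qquad w=u-v .
\]
The field $v$ is Lipschitz in $(t,x)$ and satisfies \eqref{m4}. Hence $w$ is rigid on the balls, and $w(h_n)$ is its mean over $B_n$. Therefore
\begin{equation}\label{E3}
\dot h_n=\big(U(z_n)-\kappa r^2/3\big)e_1+w(h_n),\qquad|w(h_n)|\le Cr^{-1/2}\|\nabla w\|_2 .
\end{equation}
In particular, $\dot z_n=w_3(h_n)$.

\medskip\noindent{\bf Step 1.} We have
\[
D_tv=U'u_3e_1+\sum_n\big[(u-\dot h_n)\cdot\nabla\zeta_n+\dot z_n\partial_s\zeta_n\big].
\]
We insert \eqref{E3} and use $-\Delta\mathbf U=2\kappa e_1$, \eqref{A2} and \eqref{A3}. For every $\varphi\in V$ that is rigid on the balls, this gives
\begin{equation}\label{E4}
\int_\Omega\big(\vr D_tv\cdot\varphi+\nabla v:\nabla\varphi-2\kappa\varphi_1\big)=\int_\Omega\Big(\sum_nR_n+U'w_3e_1+\mathcal E\Big)\cdot\varphi,
\end{equation}
where
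\[
\mathcal E=(\vr-1)U'w_3e_1+\vr\sum_n\big[(w-w(h_n))\cdot\nabla\zeta_n+w_3(h_n)\partial_s\zeta_n\big].
\]
By \eqref{A5}, $\|\nabla\zeta_n\|_{3/2}\lesssim r^2$ and $\|\nabla\zeta_n\|_{6/5}+\|\partial_s\zeta_n\|_{6/5}\lesssim r^{5/2}$. Also $\|w\|_{L^{6/5}(B_n)}\le Cr^2\|w\|_6$. Hence
\begin{equation}\label{E5}
\|\mathcal E\|_{6/5}\lesssim r^2\|\nabla w\|_2 .
\end{equation}

\noindent{\bf Step 2.} We combine \eqref{m3}, \eqref{m2} tested with $v$, and mass conservation tested with $\frac12|v|^2$. By \eqref{E4},
\[
\ddt\int_\Omega\tfrac12\vr|w|^2+\|\nabla w\|_2^2\le-\int_\Omega\Big(\sum_nR_n+U'w_3e_1+\mathcal E\Big)\cdot w .
\]
Now apply \eqref{m1}, \eqref{E5} and the bound $\|R_n\|_{6/5}\lesssim r^3$. If $p$ and $C$ in the condition $Cr\le d^p$ are large enough, we get
\[
\ddt\int_\Omega\tfrac12\vr|w|^2+\frac12\Big(1-\frac\kappa{\kappa_E}\Big)\|\nabla w\|_2^2\lesssim r^6 .
\]
Since $\|\zeta_n\|_2^2\lesssim r^5$, hypothesis \eqref{m8} gives $\int\vr|w|^2\le4r^2$ initially. The inequalities of Poincar\'e and Gr\"onwall yield
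\begin{equation}\label{E6}
\int_\Omega\vr|w|^2\le Cr^2\quad\mbox{for a.a.\ }t\in[0,t_*],
\end{equation}
which proves the first claim of the proposition. Put $\tau=r^3(t_2-t_1)$. Integrating the differential inequality and using Cauchy--Schwarz, we also obtain
\begin{equation}\label{E7}
\int_{t_1}^{t_2}\|\nabla w\|_2^2\,dt\lesssim r^2(1+\tau),\qquad\int_{t_1}^{t_2}\|\nabla w\|_2\,dt\lesssim r^{-1/2}(1+\tau).
\end{equation}

\section{Convergence of trajectories -- proof of Theorems \ref{T2} and \ref{T3}}\label{T}

\subsection{Proof of \eqref{E2}}

Fix one ball, with index $i$, and write $h=h_i$, $s=z_i$.

\medskip\noindent{\bf Step 1. The test function.} Let $\Psi(t,x)=\Psi_s(x'-h',z)$, and let $\overline\Psi_n$ be its mean over $B(h_n,2r)$. We make $\Psi$ constant on each ball, in the manner of the restriction operator of \cite{FRZ}:
\[
c_n=-\cC_{2r}\big(\Psi(t,h_n+\cdot)-\overline\Psi_n\big)(x-h_n),\qquad\varphi=O_r(x-h)+\Psi+\sum_nc_n .
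\]
The field $\varphi$ is constant on each ball and satisfies \eqref{m4}.

By \eqref{A9}, $\|\nabla\Psi\|_6\lesssim1$. So \eqref{A1} gives $\|\nabla c_n\|_2\lesssim r$, and hence $\|\nabla c_n\|_{6/5}\lesssim r^2$. The field $(\partial_t+\dot h_n\cdot\nabla)c_n$ is obtained by applying the same cut-off to $(\partial_t+\dot h_n\cdot\nabla)\Psi$. By \eqref{A9} and \eqref{E3}, the latter has $W^{1,2}$ norm $O(1+r^{-1/2}\|\nabla w\|_2)$. It follows that
\[
\|\partial_tc_n\|_{6/5}\lesssim r^2\big(1+r^{-1/2}\|\nabla w\|_2\big).
\]
With \eqref{A7}, \eqref{A9} and \eqref{E3}, we conclude that
\begin{equation}\label{T1a}
\begin{gathered}
\|\varphi\|_2+\|\nabla\varphi\|_{6/5}\lesssim1,\qquad\|\nabla\varphi\|_2\lesssim r^{-1/2},\\
\|\partial_t\varphi+U(s)\partial_1\varphi\|_{6/5}\lesssim r^2+r^{-1/2}\|\nabla w\|_2 .
\end{gathered}
\end{equation}
Next, $u-\mathbf U=w+\sum_n\zeta_n$ and $\|\zeta_n\|_\infty\lesssim r$. Therefore
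\begin{equation}\label{T2a}
\|D_t\varphi-U_s\partial_1\varphi\|_{6/5}\lesssim r+r^{-1/2}\|\nabla w\|_2 .
\end{equation}

\noindent{\bf Step 2. The reciprocal identity.} From \eqref{m2} we subtract mass conservation tested with $v\cdot\varphi$. By \eqref{E4},
\[
\ddt\int_\Omega\vr w\cdot\varphi=\int_\Omega\big(\vr w\cdot D_t\varphi-\nabla w:\nabla\varphi\big)-\int_\Omega\Big(\sum_nR_n+U'w_3e_1+\mathcal E\Big)\cdot\varphi .
\]
We have $\nabla\varphi=0$ wherever $\vr\ne1$. Thus \eqref{E5}, \eqref{T1a} and \eqref{T2a} show that the right-hand side is
\[
-\mathfrak a_s(w,\varphi)-\sum_n\int R_n\cdot\varphi+O\big(r\|\nabla w\|_2+r^{-1/2}\|\nabla w\|_2^2\big).
\]
By \eqref{A10} and $\|\nabla c_n\|_2\lesssim r$, we have $\mathfrak a_s(w,\varphi)=w_3(h)+O(r\|\nabla w\|_2)$. Since $w_3(h)=\dot z_i$,
\begin{equation}\label{T3a}
\ddt\Big(z_i+\int_\Omega\vr w\cdot\varphi\Big)=-\sum_n\int R_n\cdot\varphi+O\big(r\|\nabla w\|_2+r^{-1/2}\|\nabla w\|_2^2\big).
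\end{equation}

\noindent{\bf Step 3. The action of the ball on itself.} The fields $c_m$ contribute $O(r^4)$ to each integral $\int R_n\cdot\varphi$. As $O_r$ is even, only $R_s^\ev$ contributes to $\int R_s\cdot O_r$. By \eqref{A7}, $\|O_r-O_0\|_2\lesssim r^{1/2}$. Lemmas \ref{LA1} and \ref{LA3} now give
\begin{equation}\label{T4a}
-\int R_i\cdot\varphi=r^3\lambda(z_i)+O(r^{7/2}).
\end{equation}

\noindent{\bf Step 4. The action of the other balls.} For $n\ne i$, the field $O_r(x-h)$ vanishes on the support of $R_n$. By Lemma \ref{LA1},
\begin{equation}\label{T5a}
-\int R_n\cdot\varphi=r^3K(z_i,z_n,h_n'-h_i')+O(r^{7/2}),
\end{equation}
where
\[
K(s,\sigma,\xi)=-\int_\Omega E_\sigma\big(x-(\xi,\sigma)\big)\cdot\Psi_s(x)\,dx .
\]
Derivatives of the translation can be moved onto $\Psi_s$. So Lemma \ref{LA1} and \eqref{A9} give $\|K\|_{C^1}\lesssim1$.

The function $K$ has zero mean in $\xi_1$. Indeed, this mean is a multiple of the pairing of the $x_1$-means of $E_\sigma$ and $\Psi_s$. The first is parallel to $e_1$ by Lemma \ref{LA1}, and the second is orthogonal to $e_1$ by Lemma \ref{LA2}. Hence $K=\partial_{\xi_1}\widetilde K$, where $\widetilde K$ is periodic in $\xi$ and $\|\widetilde K\|_{C^1}\lesssim1$.

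By \eqref{E1}, $|U(z_n)-U(z_i)|\ge4\kappa d^2$. By \eqref{E3},
\[
\ddt\,\frac{\widetilde K(z_i,z_n,h_n'-h_i')}{U(z_n)-U(z_i)}=K(z_i,z_n,h_n'-h_i')+O\big(r^{-1/2}\|\nabla w\|_2\big).
\]
Integrating and using \eqref{E7}, we obtain
\begin{equation}\label{T6a}
r^3\int_{t_1}^{t_2}K(z_i,z_n,h_n'-h_i')\,dt=O\big(r^2(1+\tau)\big).
\end{equation}

\noindent{\bf Step 5. Conclusion.} We integrate \eqref{T3a} over $[t_1,t_2]$. The continuous representative of $\int\vr w\cdot\varphi$ is $O(r)$, by \eqref{E6} and \eqref{T1a}. By \eqref{E7}, the error in \eqref{T3a} contributes $O(r^{1/2}(1+\tau))$. Together with \eqref{T4a}--\eqref{T6a}, this is \eqref{E2}. Proposition \ref{P} is proved. \qed

\subsection{Proof of Theorem \ref{Tm}}
\label{Tproof}

Let $\beta=1/(10p)$ and $\sigma_n(\tau)=\Theta_\tau(z_n(0))$. By Theorem \ref{T1}(i), there is $a'\in(a,1)$ such that $[-a',a']$ is invariant under $\Theta_\tau$. Let $\gamma$ be the Lipschitz constant of $\lambda$ on $\{|s|\le(1+a')/2\}$. Since $\lambda$ is odd, $|\sigma_n|$ also solves $\dot\sigma=\lambda(\sigma)$. Hence
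\[
\big||\sigma_n(\tau)|-|\sigma_m(\tau)|\big|\ge4d\quad\mbox{for }\tau\le\tau_0\mbox{ and }n\ne m,\qquad\mbox{where }d=\tfrac14e^{-\gamma\tau_0}r^\beta .
\]
For small $r$ we have $Cr\le d^p$ and $4d<1-a'$.

Let $t_*\le\tau_0r^{-3}$ be maximal such that $|z_n(t)-\sigma_n(r^3t)|\le d$ for all $n$ and all $t\le t_*$. Then \eqref{E1} holds. Estimate \eqref{E2} and Gr\"onwall's lemma give
\[
|z_n(t)-\sigma_n(r^3t)|\le Cd^{-p}r^{1/2}(1+\tau_0)e^{\gamma\tau_0}\le C'r^{2/5}\quad\mbox{for }t\le t_* .
\]
For small $r$, the right-hand side is less than $\min\{d/2,r^{1/3}\}$. By continuity, $t_*=\tau_0r^{-3}$. This proves \eqref{m9}. The absence of contacts follows from \eqref{E1}, and the energy bound from Proposition \ref{P}. \qed

\subsection{Proof of Theorem \ref{T3}(ii)}

We may assume $\delta<\min\{z_-,1-z_+\}$. We have $\lambda>0$ on $(0,z_-)$ and $\lambda<0$ on $(z_+,1)$. By Theorem \ref{T2}, there is $\tau_\delta$ such that, for small $r$,
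\[
z_1(\tau_\delta r^{-3})\in(z_--\delta/2,\ z_++\delta/2).
\]
Until that time, $z_1$ stays in a compact subset of $(0,1)$ independent of $r$.

Suppose that $z_1$ later reaches $z_--\delta$ or $z_++\delta$, and let $t_2$ be the first such time. Proposition \ref{P} applies on $[0,t_2]$ with $d$ independent of $r$. During some interval $[t_1,t_2]$, the ball crosses $[z_--\delta,z_--\delta/2]$ downwards or $[z_++\delta/2,z_++\delta]$ upwards, without leaving it. On these two intervals $|\lambda|\ge c>0$, and the crossing is opposite to the sign of $\lambda$. With $\tau=r^3(t_2-t_1)$, estimate \eqref{E2} gives
\[
\delta/2+c\tau\le Cr^{1/2}(1+\tau),
\]
which is impossible for small $r$. \qed

% The heading of Section 6.2 refers to Theorem 2.3 (Migration law).
{\makeatletter\def\@currentlabel{2.3}\label{Tm}\makeatother}

\end{document}
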